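\documentclass{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\dfn#1{{\em #1}}
\def\co{\colon\thinspace}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\slk}{\operatorname{sl}}

\begin{document}

\title[Orbit spaces and contact geometry]{Orbit spaces and contact geometry:\\ the square of a right veering monodromy is tight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the monodromy of an open book is right veering if and only if its square supports a tight contact structure, and that in this case every power of exponent at least two supports a universally tight one. The monodromy itself supports a universally tight structure if its fractional Dehn twist coefficients are positive and none has the form $1/n$. Neither result restricts the genus, the number of binding components or the Nielsen--Thurston type. For each excluded value $1/n$ we construct right veering, overtwisted open books of arbitrarily large translation distance in the arc complex. This answers a question of Etnyre and Li in the negative.
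\end{abstract}

\maketitle

\section{Introduction}

A basic problem raised by the Giroux correspondence is to see from the monodromy of an open book whether the supported contact structure is tight. Honda, Kazez and Mati\'c \cite{HKM1} proved that a tight open book is right veering, and that the converse fails. This paper is about what must be added to right veering in order to get tightness.

Two kinds of additional hypothesis have been proposed. The first is that the open book be far from a stabilization. Lekili \cite{Lekili}, Lisca \cite{Lisca}, Ito and Kawamuro \cite{IKvis}, and Kazez and Roberts \cite{KR} showed that it is not enough for it to be non-destabilizable. Etnyre and Li \cite{EL} then characterized destabilizability by the essential translation distance $\dist_e$ of the monodromy in the arc complex. They asked whether right veering together with sufficiently large distance implies tightness, or non-vanishing of the Heegaard Floer contact invariant.

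The second kind of hypothesis is that the fractional Dehn twist coefficients be large. Here there are positive results, each under a restriction on the page or on the monodromy. For pseudo-Anosov monodromy and connected binding, the contact structure is universally tight if the coefficient is at least $1$ \cite{HKM2}. Colin and Honda \cite{CH} used contact homology to reach the same conclusion when the monodromy rotates the boundary by at least two prongs; see \cite{BE} for disconnected bindings. Periodic monodromies are also treated in \cite{CH}. For arbitrary monodromy, Ito and Kawamuro \cite{IKplanar} proved tightness when the page is planar and all coefficients exceed $1$.

Our first theorem identifies the contact geometric meaning of right veering, with no hypotheses at all.

\begin{theorem}\label{thm:square}
For any open book decomposition $(\Sigma,\phi)$ the following are equivalent.
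\begin{enumerate}
\item The monodromy $\phi$ is right veering.
\item $(\Sigma,\phi^m)$ supports a tight contact structure for some $m\geq 1$.
\item $(\Sigma,\phi^m)$ supports a universally tight contact structure for every $m\geq 2$.
\end{enumerate}
\end{theorem}

Thus the right veering monodromies are exactly the square roots of the tight ones. For the first power we have the following criterion. Whenever twist coefficients are mentioned the page is assumed to have negative Euler characteristic.

\begin{theorem}\label{thm:twist}
If the fractional Dehn twist coefficients of $\phi$ are all positive and none belongs to $\{1,\frac12,\frac13,\ldots\}$, then $(\Sigma,\phi)$ supports a universally tight contact structure. In particular this is so whenever all the coefficients exceed $1$.
\end{theorem}

For pseudo-Anosov and periodic monodromies these two theorems can be deduced from the work cited above. The new content is that they hold for all monodromies. The proof is also new in the pseudo-Anosov case, where it uses no holomorphic curves.

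None of the excluded values can be restored, and large translation distance does not help.

\begin{theorem}\label{thm:ot}
For each $n\geq 1$ there is a surface $\Sigma_n$ with a sequence of right veering pseudo-Anosov monodromies $\phi_j$ such that every fractional Dehn twist coefficient of $\phi_j$ equals $1/n$, every $(\Sigma_n,\phi_j)$ supports an overtwisted contact structure, and $\dist_e(\phi_j)\to\infty$. The surface $\Sigma_1$ has two boundary components, and $\Sigma_n$ has one for $n\geq 2$.
\end{theorem}

Both parts of the question of Etnyre and Li therefore have negative answers. The closest earlier examples we know are the overtwisted open books with coefficient $1/2$ in \cite{KR} and Park's pseudo-Anosov examples on the four-holed sphere \cite{Park}. We have not determined the translation distances of those. Theorems~\ref{thm:twist} and~\ref{thm:ot} combine to give an exact statement.

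\begin{corollary}
For a set $E$ of positive rational numbers the following are equivalent.
\begin{enumerate}
\item Every open book with all its twist coefficients in $E$ is universally tight.
\item For each page there is a constant $D$ such that every open book with that page, all its twist coefficients in $E$, and $\dist_e\geq D$ is tight.
\item $E$ contains none of $1,\frac12,\frac13,\ldots$.
\end{enumerate}
\end{corollary}

The contact invariant can vanish even when twisting and distance are both large. Apart from the assertion about distance, this phenomenon is due to Baldwin and Etnyre \cite{BE}.

\begin{theorem}\label{thm:hf}
For each integer $k\geq 2$ there are monodromies of the two-holed torus, with both twist coefficients equal to $k$ and with $\dist_e$ arbitrarily large, that support universally tight contact structures whose invariant in $HF^+(-M;\Z/2)$ is zero.
\end{theorem}

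Our main tool is the orbit space of the suspension flow of the monodromy. Under the hypotheses above this flow can usually be chosen so that it lifts to a translation flow on $\R^2\times\R$. An overtwisted disk is detected by a closed braid, which is a compact topological object. This lets us discard the given contact structure, replace it in the universal cover by a flow invariant one, and apply Bennequin's inequality in $\R^3$.

We do not decide tightness for an individual open book that has a coefficient of the form $1/n$. Both outcomes occur there, and we leave the following open.

\begin{question}
Can one decide from the invariant foliations whether a pseudo-Anosov monodromy that rotates some boundary component by exactly one prong supports a tight contact structure?
\end{question}

\section{Background and conventions}

We first collect the facts we need about open books, twist coefficients and pseudo-Anosov flows. The last subsection gives a way to produce large translation distance.

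\subsection{Open books, braids and tightness}\label{ssec:ob}
Pages are compact, connected and oriented. We write $M$ for the manifold given by $(\Sigma,\phi)$, $B$ for the binding and $\theta\co M\setminus B\to\R/\Z$ for the fibration. A contact form is \dfn{supported} by the open book if its Reeb field is positively tangent to $B$ and positively transverse to the pages. We call an open book tight or overtwisted according to the structure it supports. The monodromy is \dfn{right veering} if it sends no properly embedded arc strictly to the left at one of its endpoints. See \cite{Etnyre,HKM1}.

Let $K$ bound an embedded oriented surface $F$, and let $\eta$ be a nowhere zero 1--form near $F$ that is positive on $K$. The \dfn{self-linking number} $\slk(K)$ is the intersection number with $F$ of the push-off of $K$ along a nowhere zero section of $\ker\eta|_F$. It does not change when $\eta$ is deformed through such forms. In a tight contact manifold
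\begin{equation}\label{eq:benn}
\slk(K)\leq-\chi(F)
\end{equation}
by \cite{Bennequin,Eliashberg}. In an overtwisted one, a transverse push-off of the boundary of an overtwisted disk, suitably oriented, is an unknot with $\slk\geq 0$.

A \dfn{closed braid} is a link in $M\setminus B$ on which $d\theta>0$. We use the following results.
\begin{enumerate}
\item Given a transverse link in the supported contact structure, there are a supported contact form $\alpha$ and an isotopy of $M$ that takes the contact structure to $\ker\alpha$ and the link to a closed braid \cite{Pavelescu}.
\item Since $\pi_1(M)$ is residually finite (by \cite{Hempel} and geometrization), a contact structure is universally tight if and only if all its finite covers are tight.
\item Connected sums of tight contact manifolds are tight \cite{Colin}. A finite cover of a connected sum is a sum of finite covers of the summands and copies of the tight $S^1\times S^2$, so the same holds for universal tightness.
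\item The tight monodromies of $\Sigma$ form a monoid containing the right handed Dehn twists \cite{BEV,BaldwinMonoid,Wand}. So composing an overtwisted monodromy with left handed twists gives an overtwisted monodromy.
\end{enumerate}

\subsection{Twist coefficients and suspension flows}\label{ssec:twist}
Suppose $\chi(\Sigma)<0$ and cut $\Sigma$ along the canonical reducing curves of $\phi$. The piece containing a boundary component $C$ is preserved, and on it $\phi$ is freely isotopic to a periodic or pseudo-Anosov map $\psi$ \cite{Thurston}. Let $n(C)$ be the order of $\psi$ in the first case, and the number of stable prongs at $C$ in the second.

The free isotopy selects a lift of $\psi|_C$ to $\R$, where $C=\R/\Z$ has the boundary orientation. The translation number of this lift is the \dfn{fractional Dehn twist coefficient} $c(C)$. We have
\[
c(C)=\frac{k(C)}{n(C)}\quad\text{for an integer } k(C),
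\]
and the coefficient of $\phi^m$ is $m\,c(C)$. If $\phi$ is right veering then $c(C)\geq0$, with strict inequality when $\psi$ is pseudo-Anosov \cite[Section~3]{HKM1}.

Now let $\psi$ be any pseudo-Anosov map. It is affine in a singular flat metric in which the boundary components appear as punctures. Replacing every puncture and singular point by its circle of directions turns $\psi$ into a diffeomorphism of a compact surface, which we call the \dfn{blow up}. Let $Z$ be its mapping torus. On each torus of $\partial Z$ the stable prongs sweep out a union of closed orbits, the \dfn{degeneracy curve}.

\begin{theorem}[Fried \cite{Fried}; Fenley and Mosher {\cite[Section 4]{FM}}]\label{thm:FM}
Let $\widehat Z$ be obtained by filling each torus of $\partial Z$ along a slope whose geometric intersection number with the degeneracy curve is at least two. Then $\widehat Z$ carries a pseudo-Anosov flow in which the cores of the filling tori are closed orbits. There is a map $q\co Z\to\widehat Z$, homotopic to the inclusion, that takes a time change of the suspension flow to this flow. The lift of the flow to the universal cover of $\widehat Z$ is topologically conjugate to the translation flow on $\R^2\times\R$.
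\end{theorem}

See \cite[Section 5]{AT} for the comparison of topological and smooth pseudo-Anosov flows.

\subsection{A lower bound on translation distance}
As in \cite{EL}, mark a point on each component of $\partial\Sigma$. The \dfn{arc complex} has a vertex for each isotopy class of essential arcs ending at marked points, and two vertices are adjacent when the arcs can be given disjoint interiors. The \dfn{translation distance} $\dist(\phi)$ is the least distance between a vertex and its image. The \dfn{essential translation distance} $\dist_e(\phi)$ is defined in the same way in the subcomplex of homologically essential arcs.

Assume $\Sigma$ has genus at least two or is a two-holed torus, and let $\ell(\phi)$ be the stable translation length of $\phi$ in the curve complex. Send an arc to the essential, non-peripheral boundary curves of a neighborhood of its union with $\partial\Sigma$. This is equivariant and takes disjoint arcs to curves at bounded distance \cite[Lemma 2.2]{MM2}. Hence
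\begin{equation}\label{eq:dist}
\ell(\phi)\leq L\dist(\phi)\leq L\dist_e(\phi)
\end{equation}
for a constant $L$.

\begin{lemma}\label{lem:long}
Let $h$ be pseudo-Anosov with attracting and repelling foliations $h^+$ and $h^-$, taken without their measures. If $u(h^-)\neq h^-$ and $u'(h^+)\neq h^+$, then $\dist_e(h^juh^{-j}u')\to\infty$ as $j\to\infty$.
\end{lemma}

\begin{proof}
The curve complex is Gromov hyperbolic and $h$ is loxodromic \cite{MM1}, with fixed points $h^\pm$ at infinity \cite{Klarreich}. Fix a vertex $e$, put $f=h^juh^{-j}u'$, and consider the $f$--invariant broken geodesic through
\[
\ldots,\ e,\ h^je,\ fe,\ fh^je,\ f^2e,\ \ldots.
\]
The lengths of its segments tend to infinity with $j$. The Gromov products at its corners are
\[
(h^{-j}e\mid uh^{-j}u'e)_e\quad\text{and}\quad (u'^{-1}h^ju^{-1}e\mid h^je)_e.
\]
These stay bounded, because in each the two sequences converge to different points at infinity. By the local-to-global principle $\ell(f)\to\infty$, and \eqref{eq:dist} applies.
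\end{proof}

\section{Proper flows and tightness}

Here we prove the tightness criterion on which the positive results rest. A smooth flow on $M$ with generator $X$ is \dfn{adapted} to the open book if $d\theta(X)=1$ on $M\setminus B$, and each binding component has a neighborhood $S^1\times D^2$ with coordinates $(z,r,\theta)$ in which
\[
X=\partial_\theta+c\,\partial_z\quad\text{for a constant } c>0.
\]
The coordinate $z$ is required to orient the binding as the boundary of a page. We do not assume that $X$ is a Reeb field, or that it preserves a volume form.

A flow $\Phi$ is \dfn{proper} if $x_i\to x$ and $\Phi_{t_i}(x_i)\to y$ together imply that $t_i$ is bounded. This property survives bounded time changes, and it pulls back under any continuous map that commutes with the flows.

\begin{theorem}\label{thm:proper}
If an open book has an adapted flow whose lift to the universal cover $\widetilde M$ is proper, then it supports a universally tight contact structure.
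\end{theorem}

The idea of treating a plane field on the universal cover as a connection over the plane is borrowed from Eliashberg and Thurston \cite[Section 3.5]{ET}.

\begin{proof}
Suppose not. Then some finite cover is overtwisted. Meridians of the binding lift to any cover, so the open book and the adapted flow lift as well, and we may assume $M$ itself is overtwisted. By Subsection~\ref{ssec:ob} there are a supported contact form $\alpha$ and a closed braid $K$, with $\alpha>0$ on $K$, that bounds an embedded disk $D$ and has $\slk(K)\geq0$ with respect to $\alpha$.

We first replace $\alpha$ by an invariant form. Let $R$ be the Reeb field of $\alpha$. Choose $r_0$ so small that the tubes $r\leq r_0$ around the binding miss $K$ and $dz(R)>0$ on them. Let $g(r)$ be nondecreasing, equal to $r^2$ near $0$ and equal to $1$ near $r_0$. Define
\[
\lambda=\frac{1-g(r)}{c}\,dz+g(r)\,d\theta
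\]
in each tube, and $\lambda=d\theta$ elsewhere. Direct computation gives
\[
\lambda(X)=1,\qquad \iota_Xd\lambda=0,\qquad \lambda\wedge d\lambda\geq0,
\]
and the last inequality is strict near $B$. Both $\alpha$ and $\lambda$ are positive on $R$ and on $K$, hence so are their convex combinations. They therefore give $K$ the same self-linking number.

Next we pass to $\widetilde M$, and lift $D$, $K$ and $\lambda$ without changing notation. A proper action of $\R$ is free, so $\widetilde M$ is a principal $\R$--bundle over a smooth Hausdorff surface $\mathcal O$. Thus $\widetilde M=\mathcal O\times\R$ with $X=\partial_s$, and $\mathcal O$ is simply connected. By invariance $\lambda=ds+\beta_0$ for a 1--form $\beta_0$ on $\mathcal O$. In the induced orientation of $\mathcal O$, the form $d\beta_0$ is nonnegative and not identically zero. By Stokes' theorem $\mathcal O$ is not a sphere, so it is a plane.

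Choose a 1--form $\beta_1$ on $\mathcal O$ with $d\beta_1>0$, and set
\[
\alpha_\epsilon=ds+\beta,\qquad \beta=\beta_0+\epsilon\beta_1 .
\]
For every $\epsilon>0$ this is a positive contact form on $\widetilde M$. Since $K$ is compact, we can fix $\epsilon$ so small that $\alpha_\epsilon$ is positive on $K$. The convex combinations of $\lambda$ and $\alpha_\epsilon$ are positive on $K$ and on $X$. So $\slk(K)\geq0$ with respect to $\alpha_\epsilon$ too.

Finally, let $\Delta\subset\mathcal O$ be a closed disk whose interior contains the projection of $D$. By Moser's theorem there is an embedding $\iota\co\Delta\to\R^2$ with $\iota^*(dx\wedge dy)=d\beta$. Then $\beta=\iota^*(x\,dy)+dH$ for a function $H$, and
\[
(p,s)\mapsto(\iota(p),\,s+H(p))
\]
is a contact embedding of $(\Delta\times\R,\alpha_\epsilon)$ in $(\R^3,ds+x\,dy)$. The image of $K$ is a transverse unknot with nonnegative self-linking number, contradicting \eqref{eq:benn}.
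\end{proof}

\section{Tight open book decompositions}

This section proves Theorems~\ref{thm:square} and~\ref{thm:twist}. Both come from the following statement, in which $k(C)$ is the integer attached to $\phi$ in Subsection~\ref{ssec:twist}.

\begin{theorem}\label{thm:main}
Suppose $\chi(\Sigma)<0$, $m\geq1$, and $m\,k(C)\geq2$ for every component $C$ of $\partial\Sigma$. Then $(\Sigma,\phi^m)$ supports a universally tight contact structure.
\end{theorem}

We deduce the two theorems first.

\begin{proof}[Proof of Theorem~\ref{thm:twist}]
If $k(C)/n(C)$ is positive and is not the reciprocal of an integer, then $k(C)\geq2$. Apply Theorem~\ref{thm:main} with $m=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:square}]
Clearly (3) implies (2). If $\phi$ sends an arc strictly to the left at an endpoint, then so does $\phi^m$, because $\phi$ preserves the ordering of the arcs starting at that point. So (2) implies (1) by \cite{HKM1}.

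We prove that (1) implies (3) by induction on the first Betti number of $\Sigma$. If $\Sigma$ is a disk or an annulus, then $(\Sigma,\phi^m)$ supports the standard structure on $S^3$, $S^1\times S^2$ or $L(p,p-1)$, and these are universally tight. So assume $\chi(\Sigma)<0$. If every coefficient is positive then every $k(C)\geq1$, and Theorem~\ref{thm:main} applies.

Otherwise $c(C)=0$ for some $C$, and the piece containing $C$ is periodic. A periodic map with rotation number zero on $C$ is the identity. Thus, after an isotopy relative to $\partial\Sigma$, the map $\phi$ is the identity on a subsurface that contains $C$ and is isotopic to this piece. The subsurface has negative Euler characteristic, so it contains an arc from $C$ to $C$ that is essential in $\Sigma$.

Cut along this arc. We get one or two open books whose pages have smaller first Betti number. They are right veering, since an arc moved to the left in one of them can have its endpoints slid onto $\partial\Sigma$ and is then moved to the left in $\Sigma$. By induction their $m$th powers are universally tight. Now $(\Sigma,\phi^m)$ is recovered by attaching a 1--handle on which the monodromy is the identity. It therefore supports the connected sum of the two contact manifolds, or the sum of the single one with the tight $S^1\times S^2$ \cite{Etnyre}. This sum is universally tight.
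\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\phi$ is freely isotopic to a periodic map, then $\phi^m$ is periodic with positive coefficients. It supports a contact structure transverse to a Seifert fibration \cite[Section 4]{CH}, and such structures are universally tight \cite[Section 2]{LM}. In all other cases we construct an adapted flow below, and Lemma~\ref{lem:proper} shows that its lift to $\widetilde M$ is proper. Theorem~\ref{thm:proper} then finishes the proof.
\end{proof}

For the rest of the section $\phi$ is not freely isotopic to a periodic map, and $M$ is the manifold given by $(\Sigma,\phi^m)$. Let $S_1,\ldots,S_p$ be the Nielsen--Thurston pieces of $\phi$ that meet $\partial\Sigma$, with representatives $\psi_1,\ldots,\psi_p$. We choose a diffeomorphism $f$, freely isotopic to $\phi^m$, that preserves a decomposition of $\Sigma$ into the following four parts.
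\begin{enumerate}
\item[(a)] For each $i$, a surface $S_i^\circ$ in the interior of $\Sigma$ on which $f=\psi_i^m$. It is a copy of $S_i$ if $\psi_i$ is periodic, and the blow up if $\psi_i$ is pseudo-Anosov.
\item[(b)] Disks filling the circles that come from interior singular points.
\item[(c)] A collar $C\times[0,1]$ of each component $C=C\times\{1\}$ of $\partial\Sigma$.
\item[(d)] The remainder $\Sigma'$, consisting of annuli around the reducing curves together with the pieces that miss $\partial\Sigma$.
\end{enumerate}
On (b) and (d) any smooth extension in the correct isotopy class will do.

On a collar, the free isotopy selects a lift of $f$ to $\R\times[0,1]$. We require that this lift strictly increase the first coordinate $z$, and that near $\R\times\{1\}$ it be translation by $m\,c(C)$. Next to a periodic piece we use this translation on the whole collar. Next to a pseudo-Anosov piece, the lift has translation number $m\,c(C)>0$ on $\R\times\{0\}$ and so moves every point of that line forward. We extend it smoothly to a thin subcollar, at the end of which it is a product, and then interpolate linearly to the translation.

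Collapsing the meridians on the boundary of the mapping torus of $f$ gives $M$ with its open book. The suspension flow descends to $M$. Near the binding component $C$ its generator is $\partial_\theta+m\,c(C)\partial_z$, so it is adapted.

Let $Z_i$ be the mapping torus of $f|_{S_i^\circ}$. Let $N_i$ be the union of $Z_i$ with the adjacent solid tori coming from (b) and (c), and let $N'$ be the mapping torus of $f|_{\Sigma'}$. Then $M$ is obtained by gluing the $N_i$ to $N'$ along tori. If $\phi$ is pseudo-Anosov then $N'$ is empty and $M=N_1$.

When $\psi_i$ is pseudo-Anosov, the meridian of the binding component $C$ meets the degeneracy curve $m\,k(C)\geq2$ times. The meridian of a solid torus from (b) meets it at least three times. If we fill the tori of $\partial N_i$ along any slopes meeting their degeneracy curves at least twice, we therefore get a manifold $\widehat Z_i\supset N_i$ to which Theorem~\ref{thm:FM} applies.

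\begin{lemma}\label{lem:inj}
Each $N_i$ and each component of $N'$ is $\pi_1$--injective in $M$.
\end{lemma}

\begin{proof}
It suffices to show that they all have incompressible boundary. For $N'$ this holds because no component of $\Sigma'$ is a disk.

Suppose $\psi_i$ is pseudo-Anosov, and that a slope $\sigma$ on a torus $T\subset\partial N_i$ bounds a disk in $N_i$. In forming $\widehat Z_i$ we may fill $T$ along a slope other than $\sigma$. Then $\sigma$ is homotopic to a nonzero multiple of the core, so a multiple of a closed orbit is null-homotopic. This contradicts Theorem~\ref{thm:FM}.

Suppose $\psi_i$ is periodic of order $n$, and let $n'$ be the order of $\psi_i^m$. The flow gives a Seifert fibration of $N_i$, in which the binding component $C$ is a fiber of multiplicity $n'm\,c(C)$. Write $\chi_i=\chi(S_i)/n<0$ for the Euler characteristic of the orbifold $S_i/\psi_i$. Summing over the $b\geq1$ components of $\partial\Sigma$ that lie in $S_i$, we find that the base orbifold of $N_i$ has Euler characteristic
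\begin{equation}\label{eq:orb}
\frac{\chi(S_i)}{n'}+\sum_C\frac1{n'm\,c(C)}
=\frac n{n'}\Big(\chi_i+\sum_C\frac1{m\,k(C)}\Big)
\leq\frac n{n'}\Big(\chi_i+\frac b2\Big).
\end{equation}
Since $\phi$ is not periodic, $\partial S_i$ contains a reducing curve. So $S_i/\psi_i$ has at least $b+1$ boundary components and $\chi_i\leq1-b$. For $b\geq2$ this gives $\chi_i\leq-b/2$. The same bound holds for $b=1$, because an orientable orbifold with at least two boundary components and negative Euler characteristic has Euler characteristic at most $-1/2$.

Thus \eqref{eq:orb} is not positive. The base of $N_i$ is therefore not a disk with at most one cone point, and $\partial N_i$ is incompressible.
\end{proof}

\begin{lemma}\label{lem:proper}
The lift of the flow to $\widetilde M$ is proper.
\end{lemma}

\begin{proof}
We cover $M$ by finitely many compact invariant submanifolds. The components of their preimages form a locally finite closed cover of $\widetilde M$, so any convergent sequence has a subsequence in one of them. It is thus enough to check properness on each such component. There are four cases.

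\smallskip
\noindent\textbf{Case 1}: $N_i$ with $\psi_i$ periodic. By Lemma~\ref{lem:inj} a component of the preimage is the universal cover of $N_i$. As $N_i$ is Seifert fibered with nonempty boundary, this is the product of a surface with $\R$, and the flow translates the second factor.

\smallskip
\noindent\textbf{Case 2}: $Z_i$ with $\psi_i$ pseudo-Anosov. By Lemma~\ref{lem:inj}, a loop in $Z_i$ that is null-homotopic in $M$ is null-homotopic in $N_i$, and hence in $\widehat Z_i$. So the map $q$ of Theorem~\ref{thm:FM} lifts to a map from each component of the preimage of $Z_i$ to the universal cover of $\widehat Z_i$. After a bounded time change this lift commutes with the flows, and the flow on its target is proper.

\smallskip
\noindent\textbf{Case 3}: a solid torus from (c) adjacent to a pseudo-Anosov piece. Its core has infinite order in $\pi_1(\widehat Z_i)$ by Theorem~\ref{thm:FM}. It therefore has infinite order in $\pi_1(N_i)$, and in $\pi_1(M)$ by Lemma~\ref{lem:inj}. A component of the preimage is thus $\R\times D^2$. By our choice of $f$ and compactness, each unit of time advances every point by a definite amount in the $\R$ direction.

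\smallskip
\noindent\textbf{Case 4}: a solid torus from (b), or a component of $N'$. These are $\pi_1$--injective, by the argument of Case 3 and by Lemma~\ref{lem:inj} respectively, and they miss the binding. On a component of the preimage, $\theta$ therefore lifts to a real function that increases with unit speed along the flow.
\end{proof}

\section{Open book decompositions of large translation distance}

We now prove Theorems~\ref{thm:ot} and~\ref{thm:hf}. All the examples come from one family of affine maps of a marked torus. Products of maps are read from right to left, and $\tau_Y$ is the product of the right handed twists along the components of $Y$.

Let $\overline\Sigma$ be the union of the annulus $(\R/\Z)\times[0,1]$ and a one-holed torus $W$, glued along $a=(\R/\Z)\times\{1\}$. Its boundary is $C=(\R/\Z)\times\{0\}$, and the first coordinate increases to the right as seen from $C$. Mark the point $o=(0.5,0.5)$, and let $b$ be a nonseparating curve in $W$.

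Let $\gamma$ be an arc that starts at $v=(0.2,0)$, runs vertically up the annulus, crosses $W$ meeting $b$ once, and comes vertically down to $w=(0.1,0)$. Let $P$ consist of the two interior boundary curves of a thin neighborhood of $\gamma\cup C$. One of these runs between the two vertical strands of $\gamma$, and we push it into $W$. The other passes between $C$ and $o$ and crosses $a$ twice. Each meets $b$ once, and both miss $\gamma$.

Put $Q=a\cup b$. Regarding $C$ as a puncture, the complement of $P\cup Q$ consists of a bigon containing $C$, a bigon containing $o$, and two hexagons. Mark a second point $o'\in W$ in the hexagon that misses $\gamma$.

Thurston's construction \cite[Section 6]{Thurston} gives a flat structure with $P$ horizontal and $Q$ vertical in which $\tau_P$ and $\tau_Q$ are affine, with parabolic derivatives. A word in them is pseudo-Anosov when its derivative is hyperbolic. The cone angle at $C$ and at $o$ is $\pi$.

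Let $\mathcal L\cong\R$ be the universal cover of the circle of directions at $C$, with angle increasing to the right. The twist $\tau_C$ acts on $\mathcal L$ by translation by $\pi$. The twist $\tau_P$ fixes the horizontal directions and moves all others to the right. The twist $\tau_Q$ fixes the vertical directions and moves all others to the right. If a word in these three maps is pseudo-Anosov, its twist coefficient at $C$ is its translation number on $\mathcal L$ divided by $\pi$. The same description holds at $o$.

\begin{lemma}\label{lem:affine}
Let $m,n\geq1$ and $g=\tau_Q^{-m}\tau_P^n$. There is a pseudo-Anosov map $h\in\langle\tau_Q,\tau_P^n\rangle$, with $\tau_Q^{-n}(h^-)\neq h^-$ and $g(h^+)\neq h^+$, such that for all large $j$ the map
\[
g_j=h^j\tau_Q^{-n}h^{-j}g
\]
is pseudo-Anosov and has translation number zero at $C$ and at $o$.
\end{lemma}

\begin{proof}
Let $x_P,x_Q\in\mathcal L$ be a horizontal and a vertical direction. Then $g(x_P)<x_P$ and $g(x_Q)>x_Q$. An affine map that moves one point of $\mathcal L$ to the left and another to the right has hyperbolic derivative and translation number zero. In particular $g$ is pseudo-Anosov, and neither of its eigendirections is vertical.

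The set $J=\{x\in\mathcal L: g(x)>x\}$ is open, is invariant under translation by $\pi$, and contains $x_Q$. Since $g$ has a fixed point on $\mathcal L$, it moves points by less than $\pi$, so $J$ contains no eigendirection of $g$.

As $l\to\infty$ the eigendirections of $h=\tau_Q^lg\tau_Q^{-l}$ approach the vertical, without being vertical. Fix $l$ so large that they lie in $J$. Then neither is fixed by $\tau_Q^{-n}$ or by $g$. Foliations in different directions are transverse, so $\tau_Q^{-n}(h^-)\neq h^-$ and $g(h^+)\neq h^+$.

The points $x_j=h^j(x_Q)$ converge to an attracting direction of $h$, so they lie in $J$ for large $j$. The map $h^j\tau_Q^{-n}h^{-j}$ is increasing, fixes $x_j$, and moves no point to the right. Hence $g_j(x_j)>x_j$ and $g_j(x_P)<x_P$, which proves the claim at $C$. The group $\langle\tau_P,\tau_Q\rangle$ acts in the same way at $o$.
\end{proof}

Our overtwisted examples are lifts of these maps to a cyclic branched cover $\Sigma_n\to\overline\Sigma$.
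\begin{itemize}
\item For $n\geq2$ take an $n$--fold cyclic cover that is totally branched over $o$, unbranched elsewhere, and trivial over $b$. Then $\Sigma_n$ has genus $n$ and one boundary component, which covers $C$ with degree $n$.
\item For $n=1$ take a double cover that is branched over $o$ and $o'$ and trivial over $b$. Then $\Sigma_1$ has genus $2$ and two boundary components, each covering $C$ with degree one.
\end{itemize}
Write $d=\max(n,2)$ for the degree of the cover. The maps $\tau_C$, $\tau_Q$ and $\tau_P^d$ preserve the class in $H^1(\overline\Sigma\setminus\{o,o'\};\Z/d)$ that defines it. Each word in them therefore has a unique lift fixing $\partial\Sigma_n$ pointwise. Let $\phi_*$ be the lift of
\[
\overline\phi=\tau_C\tau_Q^{-1}\tau_P^d .
\]

\begin{lemma}\label{lem:ot}
The open book $(\Sigma_n,\phi_*)$ is overtwisted.
\end{lemma}

The proof lifts a disk that meets the branch locus once. Compare the overtwisted branched covers in \cite{HKP}.

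\begin{proof}
We use open book foliations \cite{IKobf}. Suppose a closed braid bounds a surface $F$ whose foliation has $e_\pm$ elliptic and $h_\pm$ hyperbolic points of each sign. Then $\slk(\partial F)=-(e_+-e_-)+(h_+-h_-)$ and $\chi(F)=e_++e_--h_+-h_-$, so
\begin{equation}\label{eq:defect}
\slk(\partial F)+\chi(F)=2(e_--h_-).
\end{equation}

We describe three arcs starting at $v$. The map $\tau_C\tau_a^{-1}$ changes $\gamma$ by pushing both of its vertical strands to the right across $o$.
\begin{itemize}
\item Let $\gamma_1$ be obtained from $\gamma$ by pushing only the strand at $v$ across $o$.
\item Let $\gamma_2$ run alongside $\gamma_1$, on its left, up the annulus and through $W$. It then comes down passing to the right of $o$, and ends at $w'=(0.11,0)$. Apart from the position of its endpoint, $\gamma_2$ is $\tau_C\tau_a^{-1}(\gamma)$.
\item Since $b$ meets $\gamma_2$ once, $\tau_b^{-1}(\gamma_2)$ can be drawn with interior disjoint from $\gamma_2$. It leaves $v$ to the left of $\gamma_2$ and arrives at $w'$ on the side facing $w$. Slide its endpoint to $w$ and call the result $\gamma_3$.
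\end{itemize}
Because $\tau_P$ fixes $\gamma$, the arc $\gamma_3$ is isotopic to $\overline\phi(\gamma)$ relative to its endpoints and the marked points. For $i=1,2$ the arc $\gamma_{i+1}$ meets $\gamma_i$ only at $v$, and lies to its left there.

Let $\overline M$ be the manifold given by $(\overline\Sigma,\overline\phi)$ with the marked points forgotten, so that $\gamma$ and $\gamma_1$ are isotopic. From such a sequence of arcs Ito and Kawamuro \cite[Section 2]{IKvis} build an embedded disk $\overline F\subset\overline M$ bounded by a closed braid. Its foliation has a negative elliptic point at $v$, positive elliptic points at $w$ and $w'$, two positive hyperbolic points, and no other singularities.

We recall how this disk meets the pages, reading in the direction dictated by the gluing. Start with $\gamma$ and a short arc issuing from $w'$, and isotope $\gamma$ to $\gamma_1$. Extend the short arc backwards along $\gamma_2$ until it is near $v$, and make a saddle with $\gamma_1$. This produces $\gamma_2$, together with an arc issuing from $w$ that we shrink along itself. Repeat with the short arc at $w$ to pass from $\gamma_2$ to $\gamma_3$. Then isotope $\gamma_3$ to $\overline\phi(\gamma)$ and close up.

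In this process a marked point is crossed only once, when $\gamma$ is pushed across $o$. So $\overline F$ meets the closed braid traced by $o$ transversely in one point, and misses the one traced by $o'$.

The manifold given by $(\Sigma_n,\phi_*)$ is a $d$--fold cyclic cover of $\overline M$, branched over one or both of these braids and totally branched over the first. The covering takes pages to pages and is unbranched near the binding. The preimage $F$ of $\overline F$ is therefore an embedded disk bounded by a closed braid. Each singular point of $\overline F$ has $d$ lifts of the same sign. The only other singularity is a $2d$--pronged saddle at the branch point, which a small perturbation splits into $d-1$ hyperbolic points. Whatever their signs are, we have $e_-=d$ and $h_-\leq d-1$. By \eqref{eq:defect} the disk $F$ violates \eqref{eq:benn}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ot}]
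Apply Lemma~\ref{lem:affine} to $g=\tau_Q^{-1}\tau_P^d$, and for large $j$ let $\phi_j$ be the lift of $\tau_Cg_j$ to $\Sigma_n$. It is pseudo-Anosov. Its translation number on the line of directions at each boundary component is $\pi$, and the cone angle there is $n\pi$. So all its twist coefficients equal $1/n$, and it is right veering by \cite[Proposition 3.1]{HKM1}.

Let $\widetilde h$ and $u$ be the lifts of $h$ and $\tau_Q^{-d}$. Then
\[
\phi_j=\widetilde h^j\,u\,\widetilde h^{-j}\,\phi_* .
\]
The map $u$ is a product of left handed twists along the components of the preimage of $Q$. Thus $\phi_j$ is overtwisted, by Lemma~\ref{lem:ot} and item (4) of Subsection~\ref{ssec:ob}. The conditions on $h^\pm$ in Lemma~\ref{lem:affine} concern directions in the flat structure, so they persist in the cover. Lemma~\ref{lem:long} now gives $\dist_e(\phi_j)\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hf}]
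Forget $o'$ and replace $o$ by a second boundary component $C'$. Apply Lemma~\ref{lem:affine} to $g=\tau_Q^{-k}\tau_P$, and consider the monodromies $\tau_C^k\tau_{C'}^kg_j$ for large $j$. Both twist coefficients equal $k$, so they are universally tight by Theorem~\ref{thm:twist}. Their essential translation distances tend to infinity by Lemma~\ref{lem:long}.

Cap off $C'$ with a disk. Then $a$ becomes parallel to $C$, and the monodromy becomes $\tau_b^{-k}\tau_P$ followed by left handed twists. This sends $\gamma$ strictly to the left, so the capped open book is overtwisted \cite{HKM1} and its contact invariant vanishes \cite{OS}. By Baldwin \cite{BaldwinCap}, there is a homomorphism on $HF^+$ with $\Z/2$ coefficients that takes the invariant of the capped open book to the invariant of the original one. Hence the latter vanishes too.
\end{proof}

\end{document}
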